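\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ade}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\CH}{CH}
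\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\newcommand{\NL}{\mathrm{NL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\alg}{\mathrm{alg}}

\title[Unfolding Noether--Lefschetz cycles in every genus]{Unfolding Noether--Lefschetz cycles in every genus and the size of the Chow ring of $\cA_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an injectivity theorem of Kudla--Millson type, in every genus $r<g/2$, for the moduli space $\cA_g$ of principally polarized abelian varieties. Each generic symplectic automorphic parameter of $\GL_{2r}$ of level one and weights $2g-1,2g-5,\dots,2g-4r+3$ contributes to the cohomology class of $\cA_r\times\cA_{g-r}$. We deduce that the algebraic classes on $\cA_g$ span a space of dimension at least $g^{(1/4+o(1))g^2}$. The tautological ring has dimension $2^{g-1}$.
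\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Kudla--Millson lift \cite{KM} sends cusp forms to linear combinations of classes of special cycles. Its injectivity means that there are at least as many independent cycle classes as cusp forms. For orthogonal Shimura varieties, injectivity in genus $1$ was proved under a splitting hypothesis by Bruinier \cite{Bru}. Zuffetti \cite{Zuf} gave a second proof, by unfolding along an isotropic line, with a view to other signatures and to higher genus. This programme is pursued for orthogonal groups in \cite{MZ}, \cite{KZ} and \cite{LZZ}.

This article treats the corresponding problem for the symplectic group, in arbitrary genus. The variety is the moduli space $\cA_g$ of principally polarized abelian varieties. The special cycles of genus $r$ are the Noether--Lefschetz cycles, which parametrize abelian varieties with an abelian subvariety of dimension $r$. They have codimension $r(g-r)$, and the simplest one is $\cA_r\times\cA_{g-r}$.

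The Chow ring of $\cA_g$ contains van der Geer's tautological ring \cite{vdG}. This is generated by the Chern classes $\lambda_i$ of the Hodge bundle and has dimension $2^{g-1}$. Explicit classes outside it were found only recently. Canning, Oprea and Pandharipande \cite{COP} proved that $[\cA_1\times\cA_5]$ is not tautological, and Iribar L\'opez \cite{IL} did the same for $[\cA_1\times\cA_{g-1}]$ with $g=12$ or $g\ge16$ even. Greer and Lian \cite{GL} related the cycles of genus $1$ to the Kudla--Millson theta series. Their generating series is a modular form of weight $2g$ with values in $H^{2g-2}(\cA_g)$, by Garc\'ia--Greer--Iribar L\'opez \cite{GGI} and Yao \cite{Yao}. Our concern is the case $r>1$, where elliptic cusp forms are replaced by the following objects.

Let $1\le r\le g/2$, and put
\[
h=g-2r,\qquad w_i=2g+3-4i\quad(1\le i\le r).
\]
A cuspidal automorphic representation of $\PGL_{2a}(\ade)$ has \emph{level one} if it is unramified at all primes. It is \emph{symplectic} if its exterior square $L$-function has a pole at $s=1$.

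\begin{defi}
We denote by $\Phi_{g,r}$ the set of unordered formal sums $\tau=\tau_1\boxplus\dots\boxplus\tau_t$ with the following properties. Each $\tau_k$ is a symplectic cuspidal representation of some $\PGL_{2a_k}(\ade)$ of level one, $\sum_k a_k=r$, and the union of the infinitesimal characters of the $\tau_k$ is $\{\pm w_1/2,\dots,\pm w_r/2\}$.
\end{defi}

For instance, $\Phi_{g,1}$ is the set of normalized eigenforms in $S_{2g}(\SL_2(\ZZ))$. We write $L(s,\tau)=\prod_kL(s,\tau_k)$. Let $\alpha_{p,1},\dots,\alpha_{p,2r}$ be the Satake parameters of $\tau$ at $p$. We denote by $\psi_\tau$ the system of Hecke eigenvalues for $\Sp_{2g}$ whose Satake parameter in $\SO_{2g+1}(\CC)$ has eigenvalues
\begin{equation}\label{eq:psi}
p^{\pm1/2}\alpha_{p,1},\ \dots,\ p^{\pm1/2}\alpha_{p,2r},\qquad p^h,\ p^{h-1},\ \dots,\ p^{-h}.
\end{equation}

In genus $1$, the product locus is the first Fourier coefficient of the generating series. Hence the Kudla--Millson lift of an eigenform is, up to a scalar, the contribution of that eigenform to the product locus. This suggests a definition in every genus which needs no theta kernel.

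\begin{defi}
The \emph{lift of genus $r$} is the linear map
\[
\Lambda_{g,r}\colon\CC[\Phi_{g,r}]\longrightarrow H^{2r(g-r)}(\cA_g,\CC)
\]
sending $\tau$ to the component of $[\cA_r\times\cA_{g-r}]$ in the generalized Hecke eigenspace of $\psi_\tau$.
\end{defi}

The values of $\Lambda_{g,r}$ are linear combinations of Noether--Lefschetz classes; see Lemma~\ref{lem:hecke}.

\begin{thm}\label{thm:inj}
If $2r<g$, then $\Lambda_{g,r}$ is injective, and so is $\lambda_1^j\cdot\Lambda_{g,r}$ for $0\le j\le\binom h2$. If $2r=g$, then $\Lambda_{g,r}(\tau)\ne0$ whenever $L(1/2,\tau)\ne0$.
\end{thm}

The genus is allowed to grow with $g$, and this has strong consequences for the Chow ring. Let $H^{2c}_{\alg}(\cA_g)$ be the image of $\CH^c(\cA_g)_\QQ$ in $H^{2c}(\cA_g,\QQ)$. Let $n_{2r}$ be the number of isometry classes of positive definite even unimodular lattices of rank $2r$ whose only automorphisms are $\pm1$.

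\begin{thm}\label{thm:size}
Let $r$ be a positive multiple of $4$ with $2r<g$, and let
\[
r(g-r)\le c\le\binom g2-r(g-r-1).
\]
Then
\[
\dim\CH^c(\cA_g)_\QQ\ \ge\ \dim H^{2c}_{\alg}(\cA_g)\ \ge\ \frac{2^{r^2}}{2r+1}\,n_{2r}.
\]
In particular, suppose that $g\to\infty$ and $c/g^2\to\gamma\in(0,1/2)$, and define $\theta\in(0,1/2]$ by $\theta(1-\theta)=\min(\gamma,\frac12-\gamma)$. Then
\[
\dim H^{2c}_{\alg}(\cA_g)\ge g^{(\theta^2+o(1))g^2}.
\]
For $\gamma=1/4$ the lower bound is $g^{(1/4+o(1))g^2}$.
\end{thm}

The tautological ring lives in codimensions at most $\binom g2$, so the theorem covers almost all of that range. For comparison, the orbifold Euler characteristic $\prod_{i=1}^g\zeta(1-2i)$ of $\cA_g$ has absolute value $g^{(1+o(1))g^2}$. As a numerical example, $n_{32}\ge1$ by \cite{Bac}, and therefore
\[
\dim\CH^{272}(\cA_{33})_\QQ>10^{75}.
\]
The lower bounds that we know of in the literature are of the order of the tautological ring. We prove no upper bound here.

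The proof of Theorem~\ref{thm:inj} goes as follows. In Section~\ref{sec:faces} we attach to $\tau$ the face of the Borel--Serre boundary with Levi factor $\prod_k\GL_{2a_k}\times\Sp_{2h}$. In Section~\ref{sec:test} we build a compactly supported closed form on this face, out of the $\tau_k$ and a subalgebra $\fa$ of the nilradical. The subalgebra records how the weights of the $\tau_k$ interlace. The main observation is that $\fa$ is transverse to a special cycle for every interlacing. In Section~\ref{sec:unfold} we unfold the integral of our form over $\cA_r\times\cA_{g-r}$. A single orbit survives, and it gives a product of modular symbols which computes $L(\frac12+h,\tau)$. For $h\ge1$ this is a convergent Euler product, which proves Theorem~\ref{thm:inj} in Section~\ref{sec:inj}. In Section~\ref{sec:size} we bound $|\Phi_{g,r}|$ from below. Only this last section uses Arthur's classification \cite{Art}.

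Several ideas come from earlier work. That special cycles restrict at the boundary to cycles with coefficients for the Levi factor was shown for orthogonal groups by Funke and Millson \cite{FM}. For $g=2r$ and $\tau$ cuspidal, our unfolding is a topological counterpart of the computation by Ginzburg, Rallis and Soudry \cite{GRS} of periods of residual Eisenstein series. The subalgebras $\fa$ define cycles of the kind occurring in Kostant's theorem \cite{Kos}. The relation between modular symbols and $L$-values is quoted as Theorem~\ref{thm:FJ}.

\section{The Noether--Lefschetz cycles}\label{sec:NL}

This section fixes the notation and collects two standard facts. Cohomology has complex coefficients unless stated otherwise. An integral over an orbifold is the integral over a finite manifold cover, divided by the index.

Let $W=\ZZ^{2g}$ with its standard symplectic form $\langle\cdot,\cdot\rangle$, let $G=\Sp(W)$, and let $\Gamma=G(\ZZ)$. Let $\cD$ be the space of complex structures $J\in G(\RR)$ such that $|v|_J^2=\langle v,Jv\rangle$ is positive definite. Then $\cA_g=\Gamma\backslash\cD$, and the Hodge bundle is dual to the bundle with fibers $(W_\RR,J)$.

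Let $\sigma\in G(\QQ)$ be an involution whose $+1$-eigenspace has dimension $2r$. Its fixed locus $\cD^\sigma$ is a complex submanifold of codimension $r(g-r)$. The sum of the $\cD^{\sigma'}$ over the $\Gamma$-conjugates $\sigma'$ of $\sigma$ descends to an algebraic cycle on $\cA_g$, called a \emph{Noether--Lefschetz cycle of genus $r$}. We denote by $\NL^r\subset H^{2r(g-r)}(\cA_g,\QQ)$ the span of the classes of these cycles.

Let $\Sigma$ be the set of involutions that act by $\pm1$ on $W^\pm$, for some orthogonal decomposition of lattices $W=W^+\oplus W^-$ with $W^+$ of rank $2r$. This is a single $\Gamma$-conjugacy class. The associated cycle $Z$ is the pushforward of $\cA_r\times\cA_{g-r}$.

The commutative Hecke algebra $\mathcal H=\CC[\Gamma\backslash G(\QQ)/\Gamma]$ acts on the finite dimensional space $H^*(\cA_g)$. The action commutes with multiplication by $\lambda_1$, since the Hodge bundle on $\cD$ is $G(\RR)$-equivariant.

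\begin{lemma}\label{lem:hecke}
The image of $\Lambda_{g,r}$ lies in $\NL^r\otimes\CC$.
\end{lemma}

\begin{proof}
Since $\gamma\cD^\sigma=\cD^{\gamma\sigma\gamma^{-1}}$ for $\gamma\in G(\QQ)$, the space $\NL^r\otimes\CC$ is $\mathcal H$-stable. The projector onto a generalized eigenspace is given by an element of $\mathcal H$.
\end{proof}

\begin{lemma}\label{lem:lambda}
The class $\lambda_1^j$ is non-zero in $H^{2j}(\cA_h)$ for $0\le j\le\binom h2$.
\end{lemma}

\begin{proof}
We use the pairing of \cite{CMOP}. We may assume $h\ge2$ and $j=\binom h2$. Pass to a neat level, and choose a smooth projective toroidal compactification whose boundary has simple normal crossings. If $\lambda_1^j$ vanished on the interior, it would be a sum of Gysin images from the boundary components \cite[Corollaire~8.2.8]{Del}. The class $\lambda_h$ restricts to zero on these components \cite[Theorem~3]{CMOP}. Hence $\lambda_h\lambda_1^j$ would have degree zero. But this degree is a non-zero multiple of the corresponding number on the Lagrangian Grassmannian, which is non-zero; see \cite{vdG}.
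\end{proof}

\section{The faces of the boundary}\label{sec:faces}

In this section we determine which components of $Z$ meet a given face of the Borel--Serre boundary. From now until Section~\ref{sec:inj} we fix $\tau=\tau_1\boxplus\dots\boxplus\tau_t\in\Phi_{g,r}$, with an ordering of the summands.

\subsection{Horospherical coordinates}
Choose a decomposition of lattices
\begin{equation}\label{eq:dec}
W=X_1\oplus\dots\oplus X_t\oplus W_0\oplus X_t^\vee\oplus\dots\oplus X_1^\vee .
\end{equation}
Here $X_k$ and $X_k^\vee$ are isotropic of rank $2a_k$ and dual to each other, the lattice $W_0$ has rank $2h$, and the summands $X_k\oplus X_k^\vee$ and $W_0$ are mutually orthogonal. Let $P=NM$ be the stabilizer in $G$ of the flag $F_k=X_1\oplus\dots\oplus X_k$, with unipotent radical $N$ and Levi factor
\[
M=\prod_k\GL(X_k)\times\Sp(W_0).
\]
We have $P(\ZZ)=N(\ZZ)\rtimes M(\ZZ)$. Put $M'=\prod_k\SL(X_k)\times\Sp(W_0)$ and $\Gamma'=N(\ZZ)\rtimes M'(\ZZ)$.

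Let $Y_k$ be the space of Euclidean metrics on $X_k\otimes\RR$ for which $X_k$ has covolume $1$. Let $\cD_0$ be the Siegel space of $W_0$, and put $\cD_M=\prod_kY_k\times\cD_0$. A point $z\in\cD_M$ defines a point $J_z\in\cD$ for which \eqref{eq:dec} is an orthogonal decomposition. For $\varepsilon\in\RR_{>0}^t$, let $a(\varepsilon)\in M(\RR)$ act by $\varepsilon_k^{-1}$ on $X_k$ and trivially on $W_0$. The Iwasawa decomposition gives a diffeomorphism
\[
N(\RR)\times\cD_M\times\RR_{>0}^t\longrightarrow\cD,\qquad(u,z,\varepsilon)\longmapsto u\,a(\varepsilon)\cdot J_z .
\]
The group $N(\RR)$ acts by left translation on the first factor. An element $m\in M(\RR)$ with determinant $\pm1$ on each $X_k$ acts by $(u,z,\varepsilon)\mapsto(mum^{-1},mz,\varepsilon)$.

The \emph{face} attached to $P$ is the oriented orbifold
\[
e=\Gamma'\backslash\big(N(\RR)\times\cD_M\big).
\]
Each $\varepsilon$ defines a map $i_\varepsilon\colon e\to\cA_g$. These maps are homotopic, and we write $i^*$ for the induced map in cohomology.

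\begin{lemma}\label{lem:hodge}
The class $i^*\lambda_1$ is the pullback of $\lambda_1$ under the projection $e\to\cA_h$.
\end{lemma}

\begin{proof}
Since $F_t$ is isotropic, the flat bundle $F_t\otimes\CC$ embeds equivariantly into the bundle $(W_\RR,J)$. The quotient is $W_0\otimes\RR$, with the complex structure given by the $\cD_0$-coordinate of $J$.
\end{proof}

\subsection{The cycles near the face}

\begin{lemma}\label{lem:deep}
Let $C\subset N(\RR)\times\cD_M$ be compact. There exists $\varepsilon$ such that every element of $\Gamma$ fixing a point of $C\times\{\varepsilon\}$ lies in $P$.
\end{lemma}

\begin{proof}
Suppose that $\varepsilon_1<\dots<\varepsilon_t<\varepsilon_{t+1}:=1$. At the point $(u,z,\varepsilon)$, a vector $v$ has length $|a(\varepsilon)^{-1}u^{-1}v|_{J_z}$. The element $a(\varepsilon)^{-1}$ scales the summands of \eqref{eq:dec} by the increasing sequence $\varepsilon_1,\dots,\varepsilon_t,1,\varepsilon_t^{-1},\dots,\varepsilon_1^{-1}$.

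There is therefore a constant $B>1$, depending only on $C$, with two properties. First, the vectors of a fixed basis of $F_k$ have length at most $B\varepsilon_k$. Second, every $v\in W\smallsetminus F_k$ has length at least $\varepsilon_{k+1}/B$. Indeed, the last non-zero component of $v$ in \eqref{eq:dec} is a lattice vector, and it is not changed by $u^{-1}$.

Take $\varepsilon_{k+1}>B^2\varepsilon_k$ for all $k$. Then $F_k$ is the span of the vectors of $W$ of length at most $B\varepsilon_k$, so every isometry of $W$ preserves it.
\end{proof}

Let $\sigma\in\Sigma\cap P(\ZZ)$, and let $\bar\sigma$ be its image in $M(\ZZ)$. Since $N$ is unipotent, we have $\sigma=u\bar\sigma u^{-1}$ for some $u\in N(\QQ)$. Hence
\begin{equation}\label{eq:slice}
\cD^\sigma=E^\sigma\times\RR_{>0}^t,\qquad E^\sigma=uN^{\bar\sigma}(\RR)\times\prod_kY_k^{\bar\sigma}\times\cD_0^{\bar\sigma}.
\end{equation}
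Put $q_k=a_k^2+a_k-1$. If the eigenspaces of $\bar\sigma$ on $X_k$ have dimensions $a_k\pm b$, then
\begin{equation}\label{eq:dimY}
\dim Y_k^{\bar\sigma}=\binom{a_k+b+1}2+\binom{a_k-b+1}2-1=q_k+b^2 .
\end{equation}
We call $\sigma$ \emph{balanced} if $b=0$ for every $k$. Choose decompositions $X_k=X_k^+\oplus X_k^-$ into sublattices of rank $a_k$. Let $\sigma_1\in M(\ZZ)$ act by $\pm1$ on $X_k^\pm$ and by $-1$ on $W_0$. It is a balanced element of $\Sigma$.

\begin{lemma}\label{lem:orbit}
Every balanced $\sigma\in\Sigma\cap P(\ZZ)$ is $\Gamma'$-conjugate to $\sigma_1$.
\end{lemma}

\begin{proof}
The projectors $(1\pm\sigma)/2$ preserve $W$ and $F_k\otimes\QQ$, hence also $F_k$. Thus $F_k=F_k^+\oplus F_k^-$, where $F_k^\pm$ is a primitive isotropic sublattice of $W^\pm$ of rank $a_1+\dots+a_k$. A unimodular symplectic lattice with a flag of primitive isotropic sublattices is determined up to isomorphism by the ranks. So $\sigma$ is conjugate to $\sigma_1$ under $P(\ZZ)$. The centralizer of $\sigma_1$ in $M(\ZZ)$ contains elements with arbitrary determinants $\pm1$ on the $X_k$. Hence the conjugating element may be taken in $\Gamma'$.
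\end{proof}

\section{The test forms}\label{sec:test}

In this section we construct the closed forms on $e$ that detect $\tau$, and we compute their Hecke eigenvalues.

\subsection{A transverse subalgebra}
We identify the Lie algebra $\fg$ of $G$ with $\Sym^2W_\QQ$. Let $\fm$ and $\fn$ be the Lie algebras of $M$ and $N$. Omitting the extension of scalars to $\QQ$, we have
\begin{equation}\label{eq:n}
\fn=\bigoplus_{k\le l}X_kX_l\ \oplus\ \bigoplus_kX_kW_0\ \oplus\ \bigoplus_{k<l}X_kX_l^\vee .
\end{equation}
It follows that $\GL(X_k)$ acts on the top exterior power of $\fn$ by $\det^{2s_k+1}$, where
\[
s_k=r+h+\sum_{l>k}a_l-\sum_{l<k}a_l .
\]

Let $I_k$ be the set of indices $i$ such that $w_i/2$ occurs in the infinitesimal character of $\tau_k$. The sets $I_k$ partition $\{1,\dots,r\}$, and $|I_k|=a_k$. Choose a basis $(x_i,x_i')_{i\in I_k}$ of $X_k$, with dual basis $(y_i,y_i')_{i\in I_k}$ of $X_k^\vee$. Let $\xi_i\in\fm$ act by $+1$ on $x_i$ and $y_i'$, by $-1$ on $x_i'$ and $y_i$, and by zero on $W_0$ and the other basis vectors. Put
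\[
\xi=\sum_{i=1}^rb_i\xi_i,\qquad b_i=r+1-i .
\]

\begin{defi}
We denote by $\fa$ the sum of the eigenspaces of $\ad\xi$ on $\fn$ with positive eigenvalue. We put $d=\dim\fa$, and we denote by $V\subset\bigwedge^d\fn_\CC$ the $M$-module generated by the line $\bigwedge^d\fa$.
\end{defi}

The element $\xi$ is regular in each $\mathfrak{gl}(X_k)$, so it defines a Borel subgroup of each $\GL(X_k)$. The subalgebra $\fa$ is stable under these Borel subgroups and under $\Sp(W_0)$. Hence $V=V_1\boxtimes\dots\boxtimes V_t$ for irreducible representations $V_k$ of $\GL(X_k)$, and $\Sp(W_0)$ acts trivially. Since $\fa$ is a nilpotent subalgebra, $\bigwedge^d\fa$ consists of cycles of the Chevalley--Eilenberg complex of $\fn$. The same is then true of $V$.

Choose a generator of the line $\bigwedge^d(\fn/\fn^{\sigma_1})$; the proof below shows that $\fn/\fn^{\sigma_1}$ has dimension $d$. The projection $\fn\to\fn/\fn^{\sigma_1}$ then gives a linear form $\kappa\colon V\to\CC$.

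\begin{prop}\label{prop:alg}
\begin{enumerate}
\item We have $V_k=V_k^0\otimes\det^{s_k}$, where $V_k^0$ is the irreducible representation of $\PGL(X_k)$ with the same infinitesimal character as $\tau_k$.
\item The form $\kappa$ is non-zero. It factors as $\kappa_1\otimes\dots\otimes\kappa_t$, where $\kappa_k\colon V_k^0\to\CC$ satisfies
\[
\kappa_k(mv)=\Big(\frac{\det m^+}{\det m^-}\Big)^{h}\kappa_k(v)\qquad\text{for }m=(m^+,m^-)\in\GL(X_k^+)\times\GL(X_k^-).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sigma_0\in M(\QQ)$ exchange $x_i$ with $x_i'$ and $y_i$ with $y_i'$, and act by $-1$ on $W_0$. It sends each $\xi_i$ to $-\xi_i$. Hence
\begin{equation}\label{eq:three}
\fn=\fa\oplus\sigma_0\fa\oplus\fn_0,
\end{equation}
where $\fn_0$ is the centralizer of $\xi$ in $\fn$. The centralizer of $\xi$ in $\fg$ is spanned by $\Sym^2W_0$ and the elements $x_ix_i'$, $x_iy_i$, $x_i'y_i'$ and $y_iy_i'$. By \eqref{eq:n}, the space $\fn_0$ is spanned by the $x_ix_i'$, and these are fixed by $\sigma_0$. Therefore $\fn^{\sigma_0}=(1+\sigma_0)\fa\oplus\fn_0$, and
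\begin{equation}\label{eq:transverse}
\fn=\fa\oplus\fn^{\sigma_0}.
\end{equation}

We prove (1). Let $\chi_i$ and $\chi_i'$ be the weights of $x_i$ and $x_i'$ under the diagonal torus of $\prod_k\GL(X_k)$. The highest weight $\mu$ of $V$ is the sum of the weights of $\fa$. Let $\rho_M$ be the half sum of the positive roots of $\prod_k\GL(X_k)$, and write
\[
\mu+\rho_M=\sum_i(m_i\chi_i+m_i'\chi_i').
\]
We have $\sigma_0\rho_M=-\rho_M$. Adding up the weights on both sides of \eqref{eq:three} thus gives
\[
m_i+m_i'+1=2s_k+1\qquad(i\in I_k).
\]

To find $m_i-m_i'$, we compute in two ways the trace $T_i$ of $\ad\xi_i$ on the sum of the positive eigenspaces of $\ad\xi$ in $\fg$. The part in $\fm$ contributes $2\rho_M(\xi_i)$, and the part in $\fn$ contributes $\mu(\xi_i)$. The part in the opposite nilradical is dual to $\sigma_0\fa$, so it also contributes $\mu(\xi_i)$. Hence $T_i=2(m_i-m_i')$.

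On the other hand, $\xi$ has the eigenvalues $\pm b_i$ on $W_\QQ$ with multiplicity $2$, and the eigenvalue $0$ with multiplicity $2h$. The positive part of $\Sym^2W_\QQ$ therefore consists of the pieces of eigenvalue $b_i\pm b_l$ for $i<l$, of dimension $4$; the pieces of eigenvalue $2b_i$, of dimension $3$; and the pieces of eigenvalue $b_i$, of dimension $4h$. This gives
\[
T_i=8(r-i)+6+4h=2w_i .
\]
We conclude that $m_i=s_k+w_i/2$ and $m_i'=s_k-w_i/2$, which is (1).

We prove (2). The involutions $\sigma_0$ and $\sigma_1$ are conjugate in $M(\QQ)$. By \eqref{eq:transverse}, some $M(\QQ)$-conjugate of $\fa$ is a complement of $\fn^{\sigma_1}$, so $\kappa\ne0$. The quotient $\fn/\fn^{\sigma_1}$ is isomorphic to the $-1$-eigenspace of $\sigma_1$, which is
\[
\bigoplus_{k,l}X_k^+X_l^-\ \oplus\ \bigoplus_kX_k^+W_0\ \oplus\ \bigoplus_{k<l}\Big(X_k^+(X_l^-)^\vee\oplus X_k^-(X_l^+)^\vee\Big).
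\]
The group $\GL(X_k^\pm)$ acts on its top exterior power by $\det^{s_k\pm h}$. This gives the stated character. Finally, $\GL_a\times\GL_a$ is a spherical subgroup of $\GL_{2a}$. So on $V_k^0$ the linear forms with a given character span at most a line, and $\kappa$ is a pure tensor.
\end{proof}

\begin{ex}
Let $r=1$. Then $\fa=x_1W_0\oplus\QQ x_1^2$ is a Heisenberg algebra of dimension $2g-3$, and $V=\Sym^{2g-2}X_1$ is the Eichler--Shimura coefficient system of weight $2g$. Let $v^\pm$ generate $X_1^\pm$. The form $\kappa$ sends $(Av^++Bv^-)^{2g-2}$ to a fixed non-zero multiple of $A^{2g-3}B$.
\end{ex}

\subsection{Modular symbols}
Let $\Delta_k=\SL(X_k^+)\times\SL(X_k^-)\cong\SL_{a_k}(\ZZ)^2$. The orbifold $\Delta_k\backslash Y_k^{\sigma_1}$ has dimension $q_k$, and it maps properly to $\SL_{2a_k}(\ZZ)\backslash Y_k$. After choosing an orientation we obtain the \emph{modular symbol}
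\[
\mathcal P_k\colon H_c^{q_k}\big(\SL_{2a_k}(\ZZ)\backslash Y_k,V_k^0\big)\longrightarrow\CC,\qquad\eta\longmapsto\int_{\Delta_k\backslash Y_k^{\sigma_1}}\kappa_k(\eta).
\]
We use the following known result.

\begin{thm}[Friedberg--Jacquet, Ash--Ginzburg, Grobner--Raghuram, Sun]\label{thm:FJ}
Let $\tau_k$ be a symplectic cuspidal representation of $\PGL_{2a_k}(\ade)$ of level one, with the infinitesimal character of $V_k^0$. Let $\kappa_k$ be a non-zero linear form on $V_k^0$ with the character of Proposition~\ref{prop:alg}(2). If $L(\frac12+h,\tau_k)\ne0$, then there is a Hecke eigenclass $\eta_k$, with the eigenvalues of $\tau_k$, such that $\mathcal P_k(\eta_k)\ne0$.
\end{thm}

This is the cohomological interpretation \cite{AG}, \cite[Section~6]{GR} of the integral of \cite{FJ}. The archimedean constant is non-zero by \cite{Sun}; see also \cite{JST}. At level one the adelic cycle of these references is $\Delta_k\backslash Y_k^{\sigma_1}$, and at each prime the spherical vector computes the local $L$-factor. The existence of $\kappa_k$ implies that $\frac12\pm h$ are critical. By the functional equation the two $L$-values vanish together, so sign conventions for $h$ play no role.

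\subsection{The forms and their Hecke eigenvalues}
Fix a non-zero form $\vol$ of top degree on $\fn$. For $v\in V$, the contraction $\iota_v\vol$ is a left invariant form on $N(\RR)$ of degree $\dim\fn-d$. It is closed, because $v$ is a cycle and $\fn$ is unimodular. The map $v\mapsto\iota_v\vol$ is $M'$-equivariant.

Let $\eta_k$ be a closed, compactly supported, $V_k^0$-valued form of degree $q_k$ on $\SL_{2a_k}(\ZZ)\backslash Y_k$. Then $\eta=\eta_1\boxtimes\dots\boxtimes\eta_t$ takes values in $V$, viewed as an $M'$-module. Let $\beta$ be a closed, compactly supported form on $\cA_h$ of degree $h(h+1)-2j$.

\begin{defi}
The \emph{test form} attached to these data is the closed, compactly supported form $\Omega=\iota_\eta\vol\wedge\beta$ on $e$. We put
\[
\cI(\alpha)=\int_ei^*\alpha\wedge\Omega\qquad\text{for }\alpha\in H^*(\cA_g).
\]
\end{defi}

Let $\mathbf 1$ be the system of Hecke eigenvalues of the trivial representation of $\Sp_{2h}$.

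\begin{prop}\label{prop:eigen}
Suppose that each $\eta_k$ represents an eigenclass with the eigenvalues of $\tau_k$. Suppose also that integration against $\beta$ kills every generalized eigenspace of $H^*(\cA_h)$ other than that of $\mathbf 1$. Then $\cI$ kills every generalized eigenspace of $H^*(\cA_g)$ other than that of $\psi_\tau$.
\end{prop}

\begin{proof}
The cohomology of $P(\ZZ)$ is computed by the $N(\RR)$-invariant forms, that is, by the complex
\[
\Big({\bigwedge}^*\fn^\vee\otimes\Omega^*(\cD_M)\Big)^{M(\ZZ)} .
\]
Since $V$ consists of cycles, evaluation on $V$ is an $M$-equivariant map of complexes $\bigwedge^*\fn_\CC^\vee\to V^\vee[-d]$. Composing it with restriction to $P(\ZZ)$, we obtain
\[
\partial\colon H^*(\cA_g)\longrightarrow H^{*-d}\big(M(\ZZ),V^\vee\big)\subset H^{*-d}\big(M'(\ZZ),V^\vee\big).
\]
Integration over the fibers $N(\ZZ)\backslash N(\RR)$ shows that $\cI(\alpha)$ is a constant multiple of the Poincar\'e pairing of $\partial\alpha$ with $\eta\wedge\beta$.

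The map $\partial$ is defined in the same way at every level. In the limit it is $G(\ade_f)$-equivariant, with values in the unnormalized induction
\[
\Ind_{P(\ade_f)}^{G(\ade_f)}H^{*-d}(M,V^\vee),
\]
where $H^*(M,V^\vee)$ is the cohomology of the adelic locally symmetric space of $M$. This is the standard description of the cohomology of a boundary stratum; see \cite{Har} and \cite{Sch}. At level one, $\partial$ therefore intertwines the Hecke operators of $G$ with their Satake transforms on $M$.

By Proposition~\ref{prop:alg}(1), the center of $\GL(X_k)$ acts on $V$ by $\det^{s_k}$. Moreover $\tau_k$ is self-dual. Hence the pairing with $\eta\wedge\beta$ kills all generalized eigenspaces for $M$ except that of
\[
\tau_1|\det|^{s_1}\boxtimes\dots\boxtimes\tau_t|\det|^{s_t}\boxtimes\mathbf 1 .
\]
The modulus character of $P$ is $\prod_k|\det|^{2s_k+1}$. So the unnormalized induction of this representation is the normalized induction of
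\[
\tau_1|\det|^{-1/2}\boxtimes\dots\boxtimes\tau_t|\det|^{-1/2}\boxtimes\mathbf 1 .
\]
Its Satake parameters are \eqref{eq:psi}.
\end{proof}

\section{The unfolding of the product cycle}\label{sec:unfold}

We now evaluate $\cI$ on the product cycle. In this section $\eta_k$ and $\beta$ need not be eigenclasses.

\begin{thm}\label{thm:unfold}
There is a constant $C_0\ne0$, independent of $\eta$ and $\beta$, such that
\[
\cI\big(\lambda_1^j\,[Z]\big)=C_0\cdot\int_{\cA_h}\lambda_1^j\wedge\beta\cdot\prod_{k=1}^t\mathcal P_k(\eta_k).
\]
\end{thm}

\begin{proof}
By Lemma~\ref{lem:hodge}, the class $i^*\lambda_1^j$ is represented by a form $\omega$ pulled back from $\cA_h$. Choose a compact set $C\subset N(\RR)\times\cD_M$ whose image in $e$ is a neighborhood of the support of $\Omega$, and choose $\varepsilon$ as in Lemma~\ref{lem:deep}.

The preimage of $Z$ in $\cD$ is the locally finite sum $\sum_{\sigma\in\Sigma}\cD^\sigma$. By the choice of $\varepsilon$, only the terms with $\sigma\in P(\ZZ)$ meet $\Gamma'C\times\{\varepsilon\}$. By \eqref{eq:slice}, these terms are transverse to $i_\varepsilon$, with preimages $E^\sigma$. Writing $\Gamma'_\sigma$ for the centralizer of $\sigma$ in $\Gamma'$, we obtain
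\begin{equation}\label{eq:unfolded}
\cI\big(\lambda_1^j\,[Z]\big)=\sum_{\sigma\in\Gamma'\backslash(\Sigma\cap P(\ZZ))}\ \pm\int_{\Gamma'_\sigma\backslash E^\sigma}\omega\wedge\Omega .
\end{equation}
Only finitely many terms meet the support of $\Omega$.

The form $\omega\wedge\Omega$ has degree exactly $q_k$ along the factor $Y_k$. If $\sigma$ is not balanced, then by \eqref{eq:dimY} some factor $Y_k^{\bar\sigma}$ of the product $E^\sigma$ has dimension greater than $q_k$. The corresponding integral vanishes. By Lemma~\ref{lem:orbit}, the only remaining term of \eqref{eq:unfolded} is that of $\sigma_1$. In particular, no cancellation can occur.

We have $E^{\sigma_1}=N^{\sigma_1}(\RR)\times\prod_kY_k^{\sigma_1}\times\cD_0$. At the cost of a positive factor, we replace $\Gamma'_{\sigma_1}$ by its subgroup of finite index
\[
N^{\sigma_1}(\ZZ)\rtimes\Big(\prod_k\Delta_k\times\Sp_{2h}(\ZZ)\Big).
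\]
The quotient of $E^{\sigma_1}$ by this group fibers over $\prod_k(\Delta_k\backslash Y_k^{\sigma_1})\times\cA_h$, with compact fiber $N^{\sigma_1}(\ZZ)\backslash N^{\sigma_1}(\RR)$. By the definition of $\kappa$, the restriction of $\iota_v\vol$ to $\fn^{\sigma_1}$ is $\kappa(v)$ times a fixed volume form. Integration over the fiber thus turns $\omega\wedge\Omega$ into a non-zero multiple of $\kappa(\eta)\wedge\omega\wedge\beta$. Since $\kappa=\kappa_1\otimes\dots\otimes\kappa_t$, the theorem follows.
\end{proof}

\section{The injectivity of the lift}\label{sec:inj}

We combine the unfolding with Proposition~\ref{prop:eigen}.

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Let $\tau\in\Phi_{g,r}$ and $0\le j\le\binom h2$. If $h\ge1$, then $L(\frac12+h,\tau_k)\ne0$ for every $k$, because the Euler product converges absolutely for $\mathrm{Re}(s)>1$ \cite{JS}. If $h=0$, this non-vanishing is our hypothesis. By Proposition~\ref{prop:alg} and Theorem~\ref{thm:FJ}, there are eigenclasses $\eta_k$ for the $\tau_k$ with $\mathcal P_k(\eta_k)\ne0$.

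The class $\lambda_1^j\in H^{2j}(\cA_h)$ is an eigenclass for $\mathbf 1$, and it is non-zero by Lemma~\ref{lem:lambda}. By Poincar\'e duality we can choose $\beta$ which kills the other generalized eigenspaces and satisfies $\int_{\cA_h}\lambda_1^j\wedge\beta\ne0$.

Multiplication by $\lambda_1$ commutes with the Hecke operators, so the $\psi_\tau$-component of $\lambda_1^j[Z]$ is $\lambda_1^j\Lambda_{g,r}(\tau)$. Proposition~\ref{prop:eigen} and Theorem~\ref{thm:unfold} give
\[
\cI\big(\lambda_1^j\Lambda_{g,r}(\tau)\big)=\cI\big(\lambda_1^j[Z]\big)\ne0 .
\]
Hence $\lambda_1^j\Lambda_{g,r}(\tau)\ne0$.

It remains to see that $\psi_\tau$ determines $\tau$. The $n$-th power sum of \eqref{eq:psi} is
\[
(p^{n/2}+p^{-n/2})\sum_l\alpha_{p,l}^n+\sum_{|l|\le h}p^{nl}.
\]
So $\psi_\tau$ determines the Satake parameters of $\tau$, and these determine $\tau$ by \cite{JS}. The non-zero classes $\lambda_1^j\Lambda_{g,r}(\tau)$ thus lie in distinct generalized eigenspaces, and they are linearly independent.
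\end{proof}

\section{The size of the Chow groups}\label{sec:size}

In this section we prove Theorem~\ref{thm:size} by counting parameters on a definite orthogonal group. The count does not distinguish cuspidal $\tau$ from sums with interlacing weights. This is why Theorem~\ref{thm:inj} was needed for all of $\Phi_{g,r}$.

Let $4\mid r$ and $2r<g$. The positive definite even lattices of rank $2r+1$ and determinant $2$ form one genus. Their special orthogonal groups are semisimple over $\ZZ$, with dual group $\Sp_{2r}(\CC)$; see \cite{CR}. Let $U$ be the irreducible representation of $\SO(2r+1)$ of highest weight
\[
\nu=(g-r,\ g-r-1,\ \dots,\ g-2r+1).
\]
With $\rho=(r-\frac12,\dots,\frac12)$, its infinitesimal character is
\begin{equation}\label{eq:nu}
\nu+\rho=\Big(\frac{w_1}2,\dots,\frac{w_r}2\Big)=2\rho+\Big(h+\frac12\Big)(1,\dots,1).
\end{equation}
The space of automorphic forms of level one and weight $U$ is
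\[
\mathcal M=\bigoplus_LU^{\SO(L)},
\]
where $L$ runs over the isometry classes in the genus.

We use the following consequence of Arthur's classification \cite{Art}, in the form proved for these groups by Ta\"ibi \cite{Tai}.

\begin{thm}[Arthur, Ta\"ibi]\label{thm:arthur}
The space $\mathcal M$ has a basis of Hecke eigenforms with pairwise distinct systems of eigenvalues. For each of them there is a formal sum $\boxplus_k\,\pi_k[d_k]$ of dimension $2r$ with the same Satake parameters and the same infinitesimal character. Here $[d]$ is the irreducible representation of $\SL_2(\CC)$ of dimension $d$. Each $\pi_k$ is a self-dual cuspidal representation of level one, which is symplectic if $d_k$ is odd.
\end{thm}

\begin{prop}\label{prop:count}
We have $|\Phi_{g,r}|\ge\dim\mathcal M\ge2^{r^2}n_{2r}/(2r+1)$.
\end{prop}

\begin{proof}
If $d_k\ge2$, then the infinitesimal character of $\pi_k[d_k]$ contains two numbers differing by $1$. No two of the numbers $\pm w_i/2$ do so. Hence every formal sum in Theorem~\ref{thm:arthur} belongs to $\Phi_{g,r}$, which proves the first inequality.

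Let $K$ be a positive definite even unimodular lattice of rank $2r$ with automorphism group $\{\pm1\}$. Put $L=K\oplus\ZZ v$, where $(v,v)=2$. The lattice $K$ has no roots, so $\pm v$ are the only roots of $L$. It follows that $L$ determines $K$. It also follows that $\SO(L)=\{1,s\}$, where $s$ is $-1$ on $K$ and fixes $v$.

In $\SO(2r+1)$, the element $s$ is conjugate to each of the $2r+1$ diagonal matrices with one entry $+1$ and all other entries $-1$. These matrices commute, their number is odd, and their product is the identity. So each of their common eigenvectors in $U$ is fixed by at least one of them. Therefore
\[
\dim U^{\SO(L)}\ge\frac{\dim U}{2r+1}.
\]
Finally, by \eqref{eq:nu}, each of the $r^2$ factors in Weyl's dimension formula for $U$ is at least $2$. Hence $\dim U\ge2^{r^2}$. Summing over $K$ gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
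We have
\[
r(g-r)+\binom h2=\binom g2-r(g-r-1),
\]
so $c=r(g-r)+j$ with $0\le j\le\binom h2$. The space $\lambda_1^j\,\NL^r$ is contained in $H^{2c}_{\alg}(\cA_g)$. By Lemma~\ref{lem:hecke} and Theorem~\ref{thm:inj}, its dimension is at least $|\Phi_{g,r}|$. The first assertion now follows from Proposition~\ref{prop:count}.

By the Minkowski--Siegel formula, the mass of the even unimodular lattices of rank $2r$ is
\[
\frac{|B_r|}{2r}\prod_{i=1}^{r-1}\frac{|B_{2i}|}{4i}=\exp\big(r^2\log r+O(r^2)\big),
\]
where the $B_i$ are the Bernoulli numbers. Bannai \cite{Ban} proved that the proportion of this mass carried by lattices with automorphism group $\{\pm1\}$ tends to $1$. Hence
\[
\log n_{2r}=r^2\log r+O(r^2)\qquad\text{as }r\to\infty .
\]

Now let $c/g^2\to\gamma$. Fix $0<\theta'<\theta$, and take $r=4\lfloor\theta'g/4\rfloor$. Then $r(g-r)/g^2$ tends to $\theta'(1-\theta')$, which is less than $\min(\gamma,\frac12-\gamma)$. So the first assertion applies for large $g$, and it gives
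\[
\log\dim H^{2c}_{\alg}(\cA_g)\ge\theta'^2g^2\log g+O(g^2).
\]
Letting $\theta'$ tend to $\theta$ completes the proof.
\end{proof}

\end{document}
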